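\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Remark}{Remark}[section]
\newtheorem{Definition}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\dist}{\operatorname{dist}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\U}{{\mathcal U}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\Sym}{{\mathcal S}}
\newcommand{\e}{\varepsilon}

\begin{document}

\title[Zero measure spectrum and rotational symmetry]{Zero measure spectrum for Harper-type operators with rotational symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for every irrational magnetic flux, a typical planar lattice Hamiltonian with exponentially decaying hopping and three-, four- or sixfold symmetry has spectrum of zero Lebesgue measure. For four- and sixfold symmetry there are no exceptions among hoppings up to third neighbors, or in an explicit flux-independent neighborhood of the nearest neighbor model.
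\end{abstract}

\maketitle

\section{Introduction}

An electron on a planar lattice $\Lambda$ in a constant magnetic field is described by a Harper-type operator on $\ell^2(\Lambda)$,
\begin{equation}\label{H}
H=\sum_{n\in\Lambda}\hat H(n)w_n,\qquad (w_n\psi)(m)=e^{\pi i\alpha\, n\wedge m}\psi(m-n).
\end{equation}
Here $\Lambda\subset\R^2$ is the square or the triangular lattice with unit spacing, $n\wedge m=n_1m_2-n_2m_1$ in a fixed basis of $\Lambda$, and $\alpha\in\R\backslash\Q$ is the flux. The hopping satisfies $\hat H(-n)=\overline{\hat H(n)}$ and, for some $h>0$,
$$
\|H\|_h:=\sum_n|\hat H(n)|e^{h|n|}<\infty.
$$
We write $\Sigma(H)$ for the spectrum and $|\Sigma(H)|$ for its Lebesgue measure.

The basic example is
\begin{equation}\label{harper}
H_0=\sum_{|n|=1}w_n.
\end{equation}
On the square lattice this is Harper's operator. Its spectra are those of the critical almost Mathieu operator, and they form Hofstadter's butterfly \cite{hof}. They have measure zero for all irrational $\alpha$. This was proved by Helffer and Sj\"ostrand \cite{hs3} when all partial quotients of $\alpha$ are large, by Last \cite{last} when they are unbounded, and by Avila and Krikorian \cite{ak} in the remaining case. Jitomirskaya and Krasovsky \cite{jk} showed that the Hausdorff dimension is at most $1/2$.

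The measure becomes positive as soon as the horizontal and vertical hoppings differ in size \cite{avms}. So one is led to ask whether the symmetry of \eqref{harper}, and not its particular form, is what makes the measure vanish. Let $M$ be the rotation by $2\pi/r$, where $r=4$ for the square lattice and $r\in\{3,6\}$ for the triangular one. We call $H$ {\it symmetric} if $\hat H(Mn)=\hat H(n)$ for all $n$, and denote by $\Sym_h^r$ the real Banach space of symmetric operators \eqref{H} with the norm $\|\cdot\|_h$. The renormalization theory of Wilkinson \cite{w1,w2} and Wilkinson--Austin \cite{wa} predicts that symmetric operators are critical, with spectrum of measure zero.

The known proofs covering all irrational $\alpha$ rest on a reduction to a three-term recursion. They have been carried over to other models with such a reduction, such as the extended Harper's model \cite{ajm} and graphene \cite{bhj}. But a symmetric perturbation lengthens the hopping in all directions at once, and an arbitrarily weak third neighbor term already destroys the reduction. Beyond such models, the only zero measure theorem we know of is the semiclassical one of \cite{hs3}. It allows small symmetric perturbations of Harper's operator, for a set of fluxes of measure zero. The recent solutions of the robust and the supercritical ten martini problems \cite{gjy1,gjy2} address a different question, the Cantor property of Schr\"odinger operators with a general potential.

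We confirm the prediction for typical operators, with no smallness assumption and no arithmetic condition.

\begin{Theorem}\label{main}
Let $\alpha\in\R\backslash\Q$, $h>0$ and $r\in\{3,4,6\}$. Then $|\Sigma(H)|=0$ for all $H\in\Sym_h^r$ outside a countable union of real analytic submanifolds of codimension one.
\end{Theorem}

\begin{Remark}
In particular, zero measure is both generic and prevalent in $\Sym_h^r$.
\end{Remark}

\begin{Remark}\label{sum}
We do not prove that the exceptional set is empty. For matrix-valued hoppings symmetry alone is not enough: the direct sum of an anisotropic Harper operator and its rotation by $\pi/2$ has spectrum of positive measure.
\end{Remark}

For the models most often used in physics, no parameters have to be excluded.

\begin{Theorem}\label{short}
Let $\alpha\in\R\backslash\Q$ and $r\in\{4,6\}$. Then $\Sigma(H)$ is a Cantor set of zero measure in each of the following cases.
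\begin{enumerate}
\item $H$ is symmetric, is not a multiple of the identity, and $\hat H(n)=0$ for $|n|>2$.
\item $H=H_0+W$ with $W\in\Sym_h^r$ and $\|W\|_h\le\e_0$. Here $\e_0=\e_0(\alpha,h)>0$, and for $h\ge3$ one can take $\e_0=1$.
\end{enumerate}
\end{Theorem}

Part (1) allows arbitrary first, second and third neighbor hoppings. Part (2) applies to the continuum model of \cite{tknn}, whose relation to Harper's operator was studied in \cite{hs}.

\begin{Theorem}\label{landau}
There is an absolute constant $c_0>0$ with the following property. Let $B>0$, $B/2\pi\notin\Q$, $A(x)=\frac B2(-x_2,x_1)$ and $0<|\lambda|\le c_0Be^{-\pi^2/B}$. Then the part in $(0,2B)$ of the spectrum of
$$
(-i\nabla-A)^2+2\lambda(\cos2\pi x_1+\cos2\pi x_2)\quad\text{on }L^2(\R^2),
$$
that is, the lowest Landau band, is a Cantor set of zero measure.
\end{Theorem}

We close with an outline of the proof. Its main idea comes from Ge, Jitomirskaya and Zhao \cite{gjz}. By Avila's global theory \cite{avila}, complexifying the phase produces an analytic function that agrees with the Lyapunov exponent on a stratum of the spectrum. In \cite{gjz} the non-tangential maximal function is used to conclude that the real part of the boundary value of the averaged Green's function agrees almost everywhere with an analytic function. This generalized reflectionless property is used there to prove absolute continuity of the integrated density of states of non-critical operators.

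For \eqref{H} there are two phases to complexify, and the acceleration becomes a lattice polygon $\Omega(E)$. Each vertex of $\Omega(E)$ has its own analytic resolvent. We prove the reflectionless property for every vertex and every matrix element (Theorem \ref{refl}). Hence, if the spectrum has positive measure, all these resolvents have the same real part. This says nothing when $\Omega(E)$ is a segment, as it is for non-critical Schr\"odinger operators. Symmetry makes $\Omega(E)$ two-dimensional, and then the identity forces $H$ to carry one-dimensional waves that cross without scattering, as in Remark \ref{sum}. We show that this is impossible in the cases of Theorem \ref{short}, and unstable in general.

\section{Preliminaries}

\subsection{The rotation algebra and the determinant}
The unitaries $w_n$ satisfy
\begin{equation}\label{weyl}
w_nw_m=e^{\pi i\alpha\,n\wedge m}w_{n+m},\qquad w_n^*=w_{-n}.
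\end{equation}
They generate the irrational rotation algebra $\A$. It is simple and has the faithful trace $\tau(X)=\langle\delta_0,X\delta_0\rangle$. Put $\hat X(n)=\tau(w_{-n}X)$ and $\|X\|_2^2=\tau(X^*X)$, and let $\A_h$ be the complex Banach algebra $\{\|X\|_h<\infty\}$. We also use formal series $\sum\hat\rho(n)w_n$. They are multiplied by \eqref{weyl} whenever the sum defining each coefficient converges absolutely, and $\tau$ is the coefficient of $w_0$.

Let $\LL(X)=\tau(\ln|X|)\in[-\infty,\infty)$ be the logarithm of the Fuglede--Kadison determinant.

\begin{Theorem}[\cite{fk,brown}]\label{fk}
$\LL$ is upper semicontinuous and plurisubharmonic. It satisfies $\LL(XY)=\LL(X)+\LL(Y)$ and $\LL(X^*)=\LL(X)$. At an invertible $X$ its differential is $Y\mapsto\Re\tau(X^{-1}Y)$.
\end{Theorem}

For $P\in\A_h$, $\zeta\in\C^2$ and $y\in\R^2$ with $|\Re\zeta|,|y|<h$, set
$$
P_\zeta=\sum_n\hat P(n)e^{\zeta\cdot n}w_n,\qquad F_P(y)=\LL(P_y).
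$$
The map $P\mapsto P_\zeta$ is multiplicative, and $(P_y)^*=(P^*)_{-y}$. For imaginary $\zeta$ it is a trace preserving automorphism of $\A$, and so is $w_n\mapsto w_{Mn}$. Thus $\LL(P_\zeta)$ depends only on $\Re\zeta$, and $F_P$ is either finite and convex or identically $-\infty$. It is even if $P=P^*$, and $M$-invariant if $\hat P$ is. It plays the role of the complexified Lyapunov exponent.

For self-adjoint $H,W\in\A$ let
$$
L(z)=\LL(H-z),\qquad G_W(z)=\tau((H-z)^{-1}W),\qquad G=G_1.
$$
Then $L$ is the logarithmic potential of the density of states and $G$ is its Borel transform. Each $G_W$ is the Borel transform of a finite real measure. By Fatou's theorem, the non-tangential maximal function
$$
G_W^*(E)=\sup_{|E'-E|<\eta}|G_W(E'+i\eta)|
$$
is finite for a.e. $E$. Since $\partial_\eta L(E+i\eta)=\Im G(E+i\eta)$,
\begin{equation}\label{lip}
L(E+i\eta)\le L(E)+\eta\,G^*(E)\qquad\text{whenever }G^*(E)<\infty.
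\end{equation}
In particular $L(E)$ is finite at such $E$.

\subsection{Quantization and regularity}
The next two statements are the counterparts of Avila's theorems on quantization of the acceleration and on regular cocycles \cite{avila}. See \cite{ajs} for cocycles of higher rank and \cite{gjyz,lwyz} for long-range operators. We include proofs, as \eqref{H} has no transfer matrix in general.

\begin{Lemma}\label{quant}
Let $P\in\A_h$ and let $P_y$ be invertible for $y$ in a connected open set. Then there is a formal series $R$ with $R_y=P_y^{-1}$ on this set. In particular $PR=RP=1$ and
\begin{equation}\label{coef}
|\hat R(n)|\le\|P_y^{-1}\|e^{-y\cdot n}.
\end{equation}
On this set $F_P$ is affine, with slope
\begin{equation}\label{slope}
k=\sum_n n\hat P(n)\hat R(-n)\in\Lambda.
\end{equation}
\end{Lemma}

\begin{proof}
$P_\zeta^{-1}$ is holomorphic in $\zeta$, and $P_{y+i\xi}^{-1}=(P_y^{-1})_{i\xi}$. So its $n$-th coefficient has the form $\hat R(n)e^{\zeta\cdot n}$. By Theorem \ref{fk}, $\nabla F_P(y)$ is the real part of $\tau(P_y^{-1}\partial P_y)$, where $\partial w_n=nw_n$. This trace is the sum in \eqref{slope}. The winding number $X\mapsto\tau(X^{-1}\partial X)$ of smooth invertible elements factors through a homomorphism on $K_1(\A)$, and takes the value $n$ at $w_n$. The classes of the $w_n$ generate $K_1(\A)$ \cite{pv}, so $k\in\Lambda$.
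\end{proof}

The proof of the converse combines Cramer's rule, as used for long-range operators in \cite{bj}, with the link between acceleration and zeros of determinants \cite{hansch}.

\begin{Proposition}\label{reg}
If $F_P$ is finite and differentiable at $y$, then $P_y$ is invertible.
\end{Proposition}

\begin{proof}
Since $\A$ has a faithful trace, it suffices to invert $Q=(P_y)^*P_y\ge0$. We have $F_Q(s)=F_P(y+s)+F_P(y-s)$. After multiplying $Q$ by a constant, $F_Q(0)=0$ and $F_Q(s)=o(|s|)$. Write $s\cdot n=s_1n_1+s_2n_2$, put $\beta=10^{-3}$, and fix a small $\delta>0$ such that $F_Q(s)<\beta\delta$ for $|s_1|,|s_2|\le\delta$. By compactness there is $b>0$ such that $\frac12\tau\ln((Q_s)^*Q_s+b^2)<\beta\delta$ for these $s$.

For $x\in\T=\R/\Z$ consider the faithful representation on $\ell^2(\Z)$,
$$
(\pi_x(w_n)u)(j)=e^{2\pi in_2(x-j\alpha)+\pi i\alpha n_1n_2}u(j-n_1).
$$
We have $\tau(X)=\int_\T\pi_x(X)(j,j)dx$. Let $q$ be a large continued fraction denominator of $\alpha$, and let $X^{(q)}(x)$ be the restriction of $\pi_x(X)$ to $[1,q]$. By unique ergodicity and polynomial approximation, for continuous $\phi$,
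$$
q^{-1}\operatorname{tr}\phi\big(X^{(q)}(x)^*X^{(q)}(x)\big)\to\tau(\phi(X^*X)),
$$
uniformly in $x$ and in $X$ in a compact set. So for large $q$ the determinant of $Q_s^{(q)}(x)$ has modulus at most $e^{\beta\delta q}$, and its adjugate has norm at most $b^{-1}e^{\beta\delta q}$.

The parameter $s_2$ replaces $x$ by $x-is_2/2\pi$, and $s_1$ conjugates by $\operatorname{diag}(e^{s_1j})$. Let $f(x)=\det Q^{(q)}(x)$ and $g=\beta\delta q-\ln|f|$. It follows that $g\ge0$ for $|\Im x|\le\delta/2\pi$, and that for real $x$,
\begin{equation}\label{cramer}
|Q^{(q)}(x)^{-1}(j,j')|\le b^{-1}e^{g(x)-\delta|j-j'|}.
\end{equation}
Jensen's inequality, applied to each eigenvector of $Q^{(q)}(x)$, gives $\int_\T\ln f\ge q\,\tau(\ln Q)=0$. Hence $\int_\T g\le\beta\delta q$, and by Jensen's formula $f$ has at most $4\beta q$ zeros with $|\Im x|\le\delta/4\pi$.

Fix $x$ and let $x_j=x-j\alpha$, with $j$ running over $q$ consecutive integers. The disks of radius $1/4q$ about the $x_j$ are disjoint. If such a disk contains no zero of $f$, Harnack's inequality gives
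$$
g(x_j)\le12q\int_{|x'-x_j|\le1/8q}g(x')dx'.
$$
So $g(x_j)>\delta q/20$ for at most $4\beta q+240\beta q<q/3$ values of $j$. Thus every $j\in\Z$ lies in an interval $I$ of length $q$, with $\dist(j,I^c)\ge q/4$, on which the restriction of $\pi_x(Q)$ has an inverse $\Gamma_I$ obeying \eqref{cramer} with $\delta q/20$ in place of $g(x)$. For $u\in\ell^2(\Z)$,
$$
u(j)=\sum_{j'\in I}\Gamma_I(j,j')(\pi_x(Q)u)(j')-\sum_{j'\in I,\,j''\notin I}\Gamma_I(j,j')\pi_x(Q)(j',j'')u(j'').
$$
The first sum is a bounded operator applied to $\pi_x(Q)u$. Since $\delta$ is small, $|\pi_x(Q)(j',j'')|\le Ce^{-2\delta|j'-j''|}$. So the kernel in the second sum is at most $Ce^{\delta q/20-\delta|j-j''|}$, and it vanishes for $|j-j''|<q/4$. Its norm is less than $1/2$ for large $q$. Hence $\pi_x(Q)$ is bounded below, and $Q$ is invertible.
\end{proof}

\subsection{The acceleration polygon}
A convex function is differentiable almost everywhere. So if $F_P$ is finite, it is locally the maximum of finitely many affine functions with slopes in $\Lambda$. The {\it chamber} $C_k(P)=\{y:\nabla F_P(y)=k\}$ is open and convex, and $P_y$ is invertible on it. Let
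$$
\U_k=\{P\in\A_h: F_P\text{ is finite and }C_k(P)\ne\emptyset\}.
$$
For $P\in\U_k$ let $R_k(P)$ be the series of Lemma \ref{quant}, and let $f_k(P)=F_P(y)-k\cdot y$ for $y\in C_k(P)$. Invertibility is an open condition and the slopes are discrete. Therefore $\U_k$ is open, the coefficients of $R_k$ are holomorphic on $\U_k$, and $f_k$ is pluriharmonic. By Theorem \ref{fk} and convexity,
\begin{equation}\label{support}
df_k(P)W=\Re\tau(R_k(P)W),\qquad F_P(y)\ge f_k(P)+k\cdot y\quad\text{for all }|y|<h.
\end{equation}
For fixed $H$ we abbreviate $F_{H-z}$, $R_k(H-z)$, $f_k(H-z)$ to $F_z$, $R_k(z)$, $f_k(z)$.

For real $E$ with $L(E)>-\infty$, the {\it acceleration polygon} $\Omega(E)$ is the subdifferential of $F_E$ at $0$. Its vertices lie in $\Lambda$, and $\Omega(E)=-\Omega(E)$. For small $y$,
\begin{equation}\label{cone}
F_E(y)=L(E)+\max_{k\in\Omega(E)}k\cdot y.
\end{equation}
For each vertex $k$ we have $H-E\in\U_k$, $f_k(E)=L(E)$ and $R_{-k}(E)=R_k(E)^*$. By Lemma \ref{quant} and Proposition \ref{reg}, $E\in\Sigma(H)$ if and only if $\Omega(E)\neq\{0\}$. If $H$ is symmetric, $\Omega(E)$ is $M$-invariant, and so it is two-dimensional for $E\in\Sigma(H)$.

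\section{Proof for the short range case}

All our results rest on the following form of the generalized reflectionless property of \cite{gjz}. It needs no symmetry.

\begin{Theorem}\label{refl}
Let $H\in\A_h$ be self-adjoint. For a.e. $E\in\Sigma(H)$, every vertex $k$ of $\Omega(E)$ and every self-adjoint $W$ of finite range,
$$
\Re G_W(E+i0)=\Re\tau(R_k(E)W).
$$
\end{Theorem}

We first deduce Theorems \ref{short} and \ref{landau}, and prove Theorem \ref{refl} in Section \ref{secrefl}.

\subsection{Transparent energies}
\begin{Definition}
An energy $E\in\Sigma(H)$ is transparent if $G^*(E)<\infty$ and, for all vertices $k,k'$ of $\Omega(E)$ and all $z$ in a complex disk about $E$,
\begin{equation}\label{transp}
R_k(z)+R_{-k}(z)=R_{k'}(z)+R_{-k'}(z).
\end{equation}
\end{Definition}

\begin{Lemma}\label{ae}
Almost every $E\in\Sigma(H)$ is transparent.
\end{Lemma}

\begin{proof}
We have $2\Re\tau(R_k(E)W)=\tau((R_k(E)+R_{-k}(E))W)$. So Theorem \ref{refl} gives \eqref{transp} at $z=E$ for a.e. $E\in\Sigma(H)$. Sort these energies into countably many classes according to $\Omega(E)$. All but countably many of them are accumulation points of their class, and at those the identity theorem applies.
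\end{proof}

Let $H$ be symmetric and let $E$ be transparent. Fix adjacent vertices $k,k'$ of $\Omega=\Omega(E)$. Let $e=(k-k')/|k-k'|$, and let $\nu$ be the outer unit normal to the edge $[k',k]$. The jump of the resolvent across this edge turns out to be a wave confined near the line $\R e$.

\begin{Proposition}\label{wave}
There are $0<\delta<h/3$ and $C_0>0$ such that the following holds for all small $\eta>0$. Let $z=E+i\eta$, $P=H-z$ and $\e=3C_0\eta$. Then
\begin{equation}\label{four}
\pm(\delta\nu+\e e)\in C_{\pm k}(P),\qquad\pm(\delta\nu-\e e)\in C_{\pm k'}(P).
\end{equation}
The series $\rho=R_k(z)-R_{k'}(z)$ is nonzero, satisfies $P\rho=\rho P=0$, and for some $C_*=C_*(\eta)$,
\begin{equation}\label{confined}
|\hat\rho(n)|\le C_*\exp(-\delta|\nu\cdot n|+\e|n|).
\end{equation}
\end{Proposition}

\begin{proof}
Choose $\delta$ so that \eqref{cone} holds for $|y|\le3\delta$. Choose $C_0\ge G^*(E)$ so that $f_\kappa(z)\ge L(E)-C_0\eta$ for all vertices $\kappa$ and small $\eta$. By \eqref{support}, $F_z\ge F_E-C_0\eta$ on $|y|\le3\delta$. By upper semicontinuity and convexity, $F_z\to F_E$ locally uniformly on $|y|<3\delta$ as $\eta\to0$. Hence the slopes of $F_z$ on $|y|\le2\delta$ approach $\Omega$. They are lattice points, so they lie in $\Omega$ for small $\eta$.

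Thus on $|y|\le2\delta$ each affine piece of $F_z$ has the form $c_\kappa+\kappa\cdot y$ with $\kappa\in\Omega\cap\Lambda$. By \eqref{lip}, $c_\kappa\le F_z(0)\le L(E)+C_0\eta$. Let $y=\delta\nu+\e e$ and $\kappa\ne k$. If $\kappa$ lies on the edge $[k',k]$, then $(k-\kappa)\cdot y\ge\e>2C_0\eta$. Otherwise $(k-\kappa)\cdot y$ is bounded below by a positive constant. In both cases $f_k(z)+k\cdot y>c_\kappa+\kappa\cdot y$, so $y\in C_k(P)$. The other three points are treated in the same way.

By \eqref{transp}, we also have $\rho=R_{-k'}(z)-R_{-k}(z)$. Apply \eqref{coef} at the points \eqref{four}, using the first expression for $\rho$ when $\nu\cdot n\ge0$ and the second when $\nu\cdot n<0$. This gives \eqref{confined}. Finally $\rho\ne0$ by \eqref{slope}, because $k\ne k'$.
\end{proof}

Since $\|H_y-H\|=O(|y|)$, there is $0<c\le C_0$ such that $\|P_y^{-1}\|\le2/\eta$ for $|y|\le3c\eta$. By \eqref{coef} we obtain the Combes--Thomas bound
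\begin{equation}\label{ct}
|\widehat{P^{-1}}(n)|\le2\eta^{-1}e^{-3\gamma|n|},\qquad\gamma=c\eta.
\end{equation}

\begin{Lemma}\label{prim}
If $r\in\{4,6\}$ and $E$ is transparent, then every edge of $\Omega(E)$ contains a lattice point other than its endpoints.
\end{Lemma}

\begin{proof}
By \eqref{support} and \eqref{transp}, the function $f_k+f_{-k}-f_{k'}-f_{-k'}$ of $z$ is constant, and it vanishes at $E$. As $-1$ is a power of $M$, $F_z$ is even, so $f_{-k}=f_k$ and $f_{-k'}=f_{k'}$. Hence all four functions coincide.

Suppose $[k',k]$ contains no other lattice point. In the proof of \eqref{four}, the only competitor of $k$ on the edge is then $k'$, and it has the same constant term. So for fixed small $\eta$, \eqref{four} holds for all $0<\e\le3C_0\eta$, and so does \eqref{confined}, with $C_*$ depending on $\e$. Take $\e<\gamma$. By \eqref{ct} the product $P^{-1}P\rho$ converges absolutely, so $\rho=P^{-1}(P\rho)=0$, a contradiction.
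\end{proof}

\subsection{Proofs of Theorems \ref{short} and \ref{landau}}
\begin{proof}[Proof of Theorem \ref{short}]
In both cases we will see that $(H-E)_y$ is invertible for some $y$, for each $E\in\Sigma(H)$. Then $L(E)>-\infty$, so the density of states has no atoms. Since $\tau$ is faithful, $\Sigma(H)$ has no isolated points. By Lemma \ref{ae}, it remains to exclude transparent energies.

(1) Here $h$ can be taken as large as we like. For large $y$ in a generic direction one term of $(H-E)_y$ dominates the sum of the others, so $(H-E)_y$ is invertible. Since $F_E(y)\le\ln\|(H-E)_y\|$, all slopes of $F_E$ lie in the convex hull of the support of $\widehat{H-E}$. The shells $\{n\in\Lambda:|n|=d\}$ with $0<d\le2$ are single $M$-orbits, and their convex hulls are nested. So the vertices of $\Omega(E)$ form one such shell.

Let $E$ be transparent. Lemma \ref{prim} excludes $d=1$ and $d=\sqrt3$. This leaves $d=2$, and $d=\sqrt2$ on the square lattice. In these cases every vertex $k$ satisfies $k\cdot n\le d^2$ for all $n\in\Lambda$ with $|n|\le2$.

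Put $P=H-E$. For $t>0$ we get $F_E(y+tk)\le F_E(y)+td^2$. Together with \eqref{support}, this shows that $y\in C_k(P)$ implies $y+tk\in C_k(P)$. As $t\to\infty$,
$$
e^{-td^2}P_{y+tk}\to P'_y,\qquad P'=\sum_{k\cdot n=d^2}\hat P(n)w_n.
$$
Here $P'\ne0$, because $k$ lies in the convex hull of the support of $\hat P$.

If $d=2$, then $P'$ is a multiple of $w_k$. If $d=\sqrt2$, then $P'=p(w_{Mk})w_k$ with $p(\zeta)=p_{-1}\zeta^{-1}+p_0+p_1\zeta$. In this case choose $y\in C_k(P)$ so that $p$ has no zeros on the circle $|\zeta|=e^{y\cdot Mk}$. Then $P'_y$ is invertible, and by continuity its slope \eqref{slope} is $k$. So $p$ has winding number zero on the circle, and the polynomial $\zeta p(\zeta)$ has exactly one zero inside it. By the residue theorem, the mean of $1/p$ over the circle is nonzero.

In both cases $e^{td^2}(R_k(E))_{y+tk}$ converges to an operator with nonzero coefficient at $-k$. Therefore
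$$
\hat R_k(-k)\ne0,\qquad\hat R_k(n)=0\quad\text{if }k\cdot n>-d^2.
$$
This holds for every vertex. For a vertex $\kappa\ne k$ we have $\kappa\cdot(-k)>-d^2$, so $\hat R_\kappa(-k)=0$. Comparing the coefficients at $-k$ in \eqref{transp}, with $k'\ne\pm k$, gives a contradiction.

(2) We claim that there is $0<t<h$ such that $tk\in C_k(H-E)$ for all $E\in\Sigma(H)$ and all unit vectors $k\in\Lambda$. If $h\ge3$ and $\|W\|_h\le1$, take $t=2.9$. Since $|E|\le r+1$,
$$
\|(H-E)_{tk}-e^tw_k\|\le\sum_{|n|=1,\,n\ne k}e^{tk\cdot n}+r+2<18<e^t,
$$
which proves the claim in this case.

For general $h$ take $t=h/2$, and let $\Delta$ be the convex hull of the unit vectors of $\Lambda$. If $H=H_0$ and $E\in\Sigma(H_0)$, then as in (1) all slopes of $F_E$ lie in $\Delta$, and $\Omega(E)=\Delta$. So \eqref{cone} holds for all $y$, and the claim follows for $H_0$. It persists for small $W$, by openness and the compactness of $\Sigma(H_0)$.

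Subgradients of a convex function are monotone and chambers are open. So the claim gives $(k-\kappa)\cdot k>0$ for every $\kappa\in\Omega(E)\backslash\{k\}$. But a lattice vector with $|\kappa|>1$ satisfies $\kappa\cdot k\ge1$ for some unit vector $k\in\Lambda$. Hence $\Omega(E)=\Delta$, and $E$ is not transparent by Lemma \ref{prim}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{landau}]
In cyclotron and guiding center coordinates the operator takes the standard form
$$
\mathbf H=B(2\mathcal N+1)\otimes1+\lambda\sum_{n\in\Z^2,\,|n|=1}D_n\otimes\tilde w_n.
$$
Here $\mathcal N$ is the number operator of a harmonic oscillator, and the unitaries $\tilde w_n$ satisfy \eqref{weyl} with $|\alpha|=2\pi/B$. The $D_n$ are displacement operators with ground state expectation $e^{-\pi^2/B}$, and conjugation by $e^{i\pi\mathcal N/2}$ rotates the index $n$ by a right angle. Since $\A$ is simple, we may replace $\tilde w_n$ by $w_n$.

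Let $\Pi$ be the Riesz projection of $\mathbf H$ for the circle $|z-B|=B$, and let $\Pi_0$ be its value at $\lambda=0$. As in \cite{kato}, put
$$
U=(1-(\Pi-\Pi_0)^2)^{-1/2}\big(\Pi\Pi_0+(1-\Pi)(1-\Pi_0)\big).
$$
For complex $|\lambda|\le c_1B$, with $c_1$ an absolute constant, the operator $K(\lambda)=U^{-1}\mathbf H\Pi U$ on the range of $\Pi_0$ is holomorphic and has norm $O(B)$. For real $\lambda$ it is self-adjoint, and its spectrum is the lowest Landau band. We have
$$
K(\lambda)=B+\lambda e^{-\pi^2/B}H_0+\sum_{j\ge2}\lambda^jK_j.
$$
Each $K_j$ is a sum of ground state expectations of products of $j$ copies of the perturbation with functions of $\mathcal N$. So $K_j$ is symmetric and has range at most $j$. Cauchy's estimate gives $\|K_j\|_3\le CB(2j+1)^2e^{3j}(c_1B)^{-j}$. Hence $K(\lambda)=B+\lambda e^{-\pi^2/B}(H_0+W)$ with $\|W\|_3\le1$ if $c_0$ is small, and Theorem \ref{short} applies.
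\end{proof}

\subsection{Proof of Theorem \ref{refl}}\label{secrefl}
As in \cite{gjz}, we work on a union of cones over a set where the maximal function is bounded. We must differentiate in the direction $W$, along which the spectrum moves. So we replace differentiation along the spectrum by the inequality in \eqref{support} and the maximum principle.

It suffices to treat a fixed $k\in\Lambda$ and a fixed $W$ from a countable basis. Let $a\in\Q$, $K>0$, and let $Z\subset\R$ be a compact set on which
$$
H-E\in\U_k,\qquad f_k(E)=L(E),\qquad G^*,G_W^*\le K,\qquad\Re\tau(R_k(E)W)\ge a.
$$
We will show that $\Re G_W(E+i0)\ge a$ for a.e. $E\in Z$. Varying $a,K,Z$ and replacing $W$ by $-W$ then proves the theorem.

Let $\mathcal D=\{z:\Im z>\dist(\Re z,Z)\}$, so that $|G|,|G_W|\le K$ on $\mathcal D$. Let $p$ be the Poisson integral of the indicator of $\R\backslash Z$. Then $p\ge1/2$ on $\partial\mathcal D\backslash Z$, and $p(E+i0)=0$ for a.e. $E\in Z$. Fix $A>1$. For small $\eta>0$ put $t=A\eta$, $X_s=(H+sW-z-i\eta)^{-1}$ and
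$$
u_\eta(z)=\frac{\LL(H+tW-z-i\eta)-\LL(H-z-i\eta)}t=\frac1t\int_0^t\Re\tau(X_sW)ds.
$$
This function is bounded and harmonic on $\Im z>-\eta/2$. It tends to $\Re G_W(z)$ as $\eta\to0$, for $\Im z>0$.

If $z\in\overline{\mathcal D}$, then $z+i\eta\in\mathcal D$, so
$$
\|X_0\|_2^2=\frac{\Im G(z+i\eta)}{\Im z+\eta}\le\frac K\eta.
$$
From $X_s=X_0-sX_sWX_0$ and $\|X_s\|\le1/\eta$ we get $\|X_s\|_2\le(1+A\|W\|)\|X_0\|_2$. Using the same identity once more,
\begin{equation}\label{ub}
|u_\eta|\le K+A(1+A\|W\|)\|W\|^2K=:C_A\qquad\text{on }\overline{\mathcal D}.
\end{equation}

For $E\in Z$, \eqref{support} and Taylor's formula give
$$
\LL(H+tW-E-i\eta)\ge f_k(H+tW-E-i\eta)\ge L(E)+ta-C\eta-Ct^2
$$
for small $\eta$, with $C$ independent of $E$, $A$ and $\eta$. Together with \eqref{lip}, this yields
\begin{equation}\label{lb}
u_\eta\ge a_\eta:=a-(C+K)/A-Ct\qquad\text{on }Z.
\end{equation}
By \eqref{ub}, \eqref{lb} and the maximum principle for bounded harmonic functions,
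$$
u_\eta\ge a_\eta-2(C_A+|a_\eta|)\,p\qquad\text{on }\mathcal D.
$$
Let $\eta\to0$, and then let $z$ tend to $E\in Z$ vertically. We get $\Re G_W(E+i0)\ge a-(C+K)/A$ for a.e. $E\in Z$. Letting $A\to\infty$ finishes the proof.\qed

\section{Proof for the typical case}

In this section $r\in\{3,4,6\}$. We show that a symmetric perturbation always destroys transparency at first order. Let $H\in\Sym_h^r$, let $E$ be transparent, and let $k,k'$ be adjacent vertices of $\Omega(E)$. On $\U_k\cap\U_{-k}\cap\U_{k'}\cap\U_{-k'}$ define
$$
\Psi=R_k+R_{-k}-R_{k'}-R_{-k'}.
$$

\begin{Theorem}\label{trans}
For every small $\eta>0$ there is $W\in\Sym_h^r$ of finite range such that $d\Psi(H-E-i\eta)W\ne0$.
\end{Theorem}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose $|\Sigma(H)|>0$. By Lemma \ref{ae} there is a transparent $E$, so $\Psi(H-z)=0$ on a disk about $E$. By Theorem \ref{trans}, for some $W\in\Sym_h^r$ and $n\in\Lambda$, the $n$-th coefficient of $d\Psi(H-z)W$ is not identically zero on this disk. It is holomorphic, so it is nonzero at some rational point $E'$ of the disk. Thus $H$ is a regular zero of the real or the imaginary part of
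$$
H'\mapsto\widehat{\Psi(H'-E')}(n).
$$
These are real analytic functions on an open subset of $\Sym_h^r$, and there are countably many choices of $k,k',n,E'$.
\end{proof}

\subsection{Coupling of crossing waves}
Let $P,\rho,\delta,\e$ be as in Proposition \ref{wave}, and $\gamma$ as in \eqref{ct}. Note that $\gamma\le\e$, and that $\gamma/\e$ and $\delta$ do not depend on $\eta$. Let $M'$ be the rotation by $\pi/2$ if $r=4$ and by $2\pi/3$ otherwise. It is a power of $M$. Put $e'=M'e$, $\nu'=M'\nu$, and define $\rho'$ by $\hat\rho'(M'n)=\hat\rho(n)$. By symmetry, $\rho'P=0$.

\begin{Proposition}\label{couple}
If $\eta$ is small, then $\sum_{j=0}^{r-1}\rho'w_{M^jn}\rho\ne0$ for some $n\in\Lambda$.
\end{Proposition}

\begin{proof}
As $z$ is not real, the waves must grow exponentially along their lines. We use this to find a coefficient in which the term $j=0$ dominates. Below, $C$ and the constants in $O(\cdot)$ are absolute. We fix a small $\theta>0$ depending only on $\gamma/\e$, and then $\eta$ so small that $\e\le\theta^3\delta$. We let $q\to\infty$ along the continued fraction denominators of $\alpha$, and put $D=q/\theta$.

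\smallskip
{\it Step 1: a peak of $\rho$.} Let $\varphi(t)=\gamma t$ for $t\le D$ and $\varphi(t)=\gamma D+2\e(t-D)$ for $t\ge D$. By \eqref{confined}, $|\hat\rho(n)|e^{-\varphi(|n|)}$ attains its maximum at some $a\in\Lambda$. With $\mu=|\hat\rho(a)|$,
\begin{equation}\label{peak}
|\hat\rho(n)|,\ |\hat\rho'(n)|\le\mu\,e^{\varphi(|n|)-\varphi(|a|)}\qquad\text{for all }n.
\end{equation}
Since $\rho\ne0$, we have $\mu\ge\mu e^{-\varphi(|a|)}\ge c_*>0$ with $c_*$ independent of $q$. Comparing with \eqref{confined}, we get $|a|\le3D$ and then $|\nu\cdot a|\le\theta q$ for large $q$.

We claim that $|a|\ge D/2$. Suppose not, and let $\rho_0$ be the part of $\rho$ with $|n-a|\le D/4$. By \eqref{peak},
$$
|\hat\rho(n)|\le\mu\exp\big(\gamma D/4+2\e(|n-a|-D/4)_+\big).
$$
So all coefficients of $P\rho_0$ are at most $\|P\|_h\,\mu e^{\gamma D/4}$. Since $P\rho_0=-P(\rho-\rho_0)$, those with $|n-a|\le D/8$ are at most
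$$
\|P\|_h\,\mu\,e^{\gamma D/4-(h-2\e)D/8}\le\|P\|_h\,\mu\,e^{-\gamma D/8}.
$$
Now compute the coefficient at $a$ of $\rho_0=P^{-1}(P\rho_0)$ using \eqref{ct}. This gives $\mu\le C(H,\eta)De^{-\gamma D/8}\mu$, which is false for large $q$.

Changing the sign of both $e$ and $e'$ if necessary, we conclude that
\begin{equation}\label{ell}
\ell:=a+M'a=|a|(e+e')+O(\theta q),\qquad D/2\le|a|\le3D.
\end{equation}

\smallskip
{\it Step 2: the main terms.} Let $K(n,m)$ be the coefficient of $w_m$ in $\rho'w_n\rho$, and let $l=m-n$. By \eqref{weyl},
\begin{equation}\label{K}
K(n,m)=e^{\pi i\alpha\,l\wedge n}\sum_{b+b'=l}\hat\rho'(b')\hat\rho(b)\,e^{\pi i\alpha\,l\wedge b}\,e^{2\pi i\alpha\,n\wedge b}.
\end{equation}
Assume $|l|\le10D$, and put $s=|\nu\cdot b|+|\nu'\cdot b'|$. Since $e$ and $e'$ are not parallel, if $l=xe+x'e'$ then
\begin{equation}\label{bb}
b=xe+O(s),\qquad b'=x'e'+O(s).
\end{equation}
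Call a term of \eqref{K} a main term if $s\le2\theta q$. There are $O(q^2)$ of them. By \eqref{confined}, any other term is at most
$$
C_*^2\exp(-\delta s+C\e(s+D))\le C_*^2\exp(-\delta s/2).
$$
So the other terms add up to $o(1)$, uniformly in $n$ and $l$. This is $o(\mu^2)$, because $\mu\ge c_*$.

\smallskip
{\it Step 3: the term $j=0$.} Take $l=\ell$. The main terms include $b=a$, and all of them have $b=a+O(\theta q)$. Up to a factor of modulus one, their sum is $T(n_1\alpha,n_2\alpha)$, where $T$ is a trigonometric polynomial on $\T^2$ of degree $O(\theta q)$ that does not depend on $n$. One of its coefficients has modulus $\mu^2$, so $\sup|T|\ge\mu^2$.

Any $q$ consecutive multiples of $\alpha$ are $2/q$-dense in $\T$. Since $\theta$ is small, Bernstein's inequality gives $n=-\ell/2+O(q)$ with $|T(n_1\alpha,n_2\alpha)|\ge\mu^2/2$. Fix this $n$ and put $m=n+\ell$. For large $q$,
\begin{equation}\label{big}
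|K(n,m)|\ge\mu^2/3.
\end{equation}

\smallskip
{\it Step 4: the terms $1\le j<r$.} By \eqref{ell},
$$
m-M^jn=\tfrac12(\ell+M^j\ell)+O(q)=|a|(x_je+x_j'e')+O(q).
$$
For $r=4$ the pairs $(x_j,x_j')$ are $(0,1)$, $(0,0)$, $(1,0)$. For $r=6$ they are
$$
(\tfrac12,1),\quad(0,\tfrac12),\quad(0,0),\quad(\tfrac12,0),\quad(1,\tfrac12),
$$
and for $r=3$ they are the second and the fourth of these. So by \eqref{bb}, in each main term of $K(M^jn,m)$, one of $|b|,|b'|$ is at most $|a|/2+Cq$ and the other is at most $|a|+Cq$. The slope of $\varphi$ lies between $\gamma$ and $2\e$. By \eqref{peak} and \eqref{ell}, each main term is therefore at most
$$
\mu^2\exp(-\gamma D/4+4C\e\theta D)\le\mu^2\exp(-\gamma D/8),
$$
by the choice of $\theta$. Hence $K(M^jn,m)=o(\mu^2)$. Together with \eqref{big}, this shows that $\sum_jK(M^jn,m)\ne0$ for large $q$.
\end{proof}

\subsection{Proof of Theorem \ref{trans}}
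Suppose that $d\Psi(P)W=0$ for all $W\in\Sym_h^r$ of finite range. For such $W$ put
$$
\dot\rho=d(R_k-R_{k'})(P)W=d(R_{-k'}-R_{-k})(P)W.
$$
For $y\in C_\kappa(P)$, the operator $(dR_\kappa(P)W)_y=-P_y^{-1}W_yP_y^{-1}$ is bounded. By \eqref{four}, it follows as before that $\dot\rho$ satisfies \eqref{confined}, with another constant. Differentiating the identity $P(R_k(P)-R_{k'}(P))=0$ gives
$$
P\dot\rho=-W\rho.
$$
The expression $|\nu\cdot b|+|\nu'\cdot b'|+|b+b'|$ is a norm on pairs $(b,b')$, and $\e\ll\delta<h$. So each coefficient of the triple product $\rho'P\dot\rho$ is an absolutely convergent sum. Therefore
$$
\rho'W\rho=-(\rho'P)\dot\rho=0.
$$
By linearity this also holds for $W=\sum_jw_{M^jn}$, whose real and imaginary parts belong to $\Sym_h^r$. This contradicts Proposition \ref{couple}.\qed

\end{document}
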